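\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ssm{\smallsetminus}
\newcommand\be{\mathbf{e}}

\begin{document}

\title[Countable orbit closures and singular systems]{Countable orbit closures for the diagonal group and singular systems of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the cyclic permutation matrix of size $d\ge 3$ and let $N\ge 2$. We determine the whole orbit of the lattice $\exp(S/N)\Z^d$ under the diagonal group, by means of a continued fraction expansion indexed by the affine symmetric group. This lattice is totally irrational and lies on no closed orbit of a proper subgroup containing the diagonal group, and yet its orbit closure is a countable union of orbits. Every divergent orbit lies in the boundary of an orbit of this kind. As applications we obtain irrational products of $d$ linear forms whose values at odd integer vectors accumulate only at rational numbers, and singular systems of $m$ linear forms in $n$ variables, given in closed form, whenever $m+n\ge 3$.
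\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge 3$, put $G=\SL(d,\R)$ and $\Gamma=\SL(d,\Z)$, and let $X=G/\Gamma$ be the space of unimodular lattices in $\R^d$. Let $A$ be the group of positive diagonal matrices in $G$. For a splitting $d=m+n$ and a real $m\times n$ matrix $s$ put
$$
g_t:=\begin{pmatrix}e^{nt}I_m&0\\0&e^{-mt}I_n\end{pmatrix}\in A,\qquad
u_s:=\begin{pmatrix}I_m&s\\0&I_n\end{pmatrix},
$$
and, using the supremum norm,
$$
\psi_s(T):=\min\{\|s\mathbf q-\mathbf p\| : \mathbf p\in\Z^m,\ \mathbf q\in\Z^n,\ 0<\|\mathbf q\|\le T\}.
$$
Following Khintchine \cite{Kh26}, $s$ is called {\sl singular} if $T^{n/m}\psi_s(T)\to0$ as $T\to\infty$. By a theorem of Dani \cite{D85} this happens exactly when $\{g_tu_s\Z^d:t\ge0\}$ diverges in $X$. Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM17} proved that singular matrices form a set of Hausdorff dimension at most $mn-\frac{mn}{m+n}$, and Das, Fishman, Simmons and Urba\'nski \cite{DFSU24} proved that equality holds. Thus a one-parameter subgroup of $A$ has plenty of irrational divergent trajectories.

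The full group $A$ behaves very differently. Margulis showed that an $A$-orbit diverges if and only if it contains a lattice homothetic to a sublattice of $\Z^d$; see \cite{TW03} and its appendix. Compact $A$-orbits are isolated in a strong sense: extending work of Cassels and Swinnerton-Dyer \cite{CSD55}, Lindenstrauss and Weiss \cite{LW01} proved that an orbit closure which contains a compact orbit is homogeneous. Margulis \cite{Mar00} conjectured that every orbit closure is homogeneous unless it has a rank one factor.

That conjecture is now known to be false. Maucourant \cite{Mau10} found counterexamples for proper subgroups of $A$. For $A$ itself, the counterexamples of Shapira \cite{Sh11} and of Lindenstrauss and Shapira \cite{LS12} are lattices with vectors on the coordinate axes. Those of Tomanov \cite{To13} come from Hilbert modular subspaces of $X$. Recently Wang and Wei \cite{WW26} constructed, among other things, non-dense orbits whose boundaries are too large to be covered by countably many orbits of proper subgroups.

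Here we go to the opposite extreme. We exhibit lattices with none of the above degeneracies whose orbit closures consist of only countably many orbits, and we compute these closures. Call $x\in X$ {\sl totally irrational} if no nonzero vector of $x$, or of the dual lattice, has a zero coordinate. Let $\be_1,\dots,\be_d$ be the standard basis, with indices read modulo $d$, and define $S$ by $S\be_k=\be_{k+1}$. Fix an integer $N\ge2$ and put
\begin{equation}\label{eq:E}
E:=\exp(S/N)\in G,\qquad\text{so that}\qquad E_{lk}=\sum_{\substack{r\ge0\\ r\equiv l-k\ (\mathrm{mod}\ d)}}\frac1{N^r\,r!}\,.
\end{equation}

The boundary will be built from split orders. Let $\mathcal P$ be a partition of $\{1,\dots,d\}$ into at least two parts, and let $\mu\in\Z^d$ satisfy $\mu_i\equiv i\pmod d$ for all $i$. We write $\Lambda(\mathcal P,\mu)$ for the unimodular lattice homothetic to
$$
\bigoplus_{I\in\mathcal P}\big\{\big(P(N\mu_i)\big)_{i\in I} : P\text{ a polynomial with integer coefficients}\big\}.
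$$

\begin{thm}\label{thm:closure}
Let $y\in X$ be homothetic to a lattice $L$ with $N\Z^d\subset L\subset\Z^d$, and let $x=Ey$.
\begin{itemize}
\item[(a)] The lattice $x$ is totally irrational. If $H\supset A$ is a closed subgroup of $G$ and $Hx$ is closed, then $H=G$.
\item[(b)] The set $\overline{Ax}\ssm Ax$ is the union of countably infinitely many divergent orbits, one of which is $Ay$.
\item[(c)] If $y=\Z^d$, then up to changing the signs of coordinates these orbits are exactly the orbits $A\Lambda(\mathcal P,\mu)$.
\end{itemize}
\end{thm}

In particular, the isolation theorem for compact orbits has no counterpart for any divergent orbit.

\begin{cor}\label{cor:isolation}
Suppose that $Ay$ is divergent. Then every neighborhood of $y$ contains a totally irrational lattice $x$ such that $\overline{Ax}$ contains $y$ and is a countable union of $A$-orbits.
\end{cor}

Our second result concerns the values of the decomposable form
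$$
F(z):=\prod_{i=1}^d(Ez)_i .
$$
An irrational nondegenerate indefinite quadratic form in three or more variables takes dense values on every residue class, as a consequence of Ratner's theorem. For products of linear forms, Shapira \cite{Sh11} proved that on every translate of almost every lattice the product of the coordinates takes dense values. The form $F$ is as far from this as an irrational form can be.

\begin{thm}\label{thm:values}
The form $F$ is not proportional to a rational form and has no zero in $\Z^d\ssm\{0\}$. Let $\mathcal Z$ be the set of $z\in\Z^d$ with no coordinate divisible by $N$. Then $|F|$ is bounded away from zero on $\mathcal Z$, and every accumulation point of $F(\mathcal Z)$ is rational. In particular $F(\mathcal Z)$ has countable closure.
\end{thm}

For example, take $d=3$, $N=2$ and $\eta_r=\sum_{j\equiv r\,(3)}1/(2^jj!)$. The values of
$$
(\eta_0z_1+\eta_2z_2+\eta_1z_3)(\eta_1z_1+\eta_0z_2+\eta_2z_3)(\eta_2z_1+\eta_1z_2+\eta_0z_3)
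$$
at odd integers $z_1,z_2,z_3$ accumulate only at nonzero rational numbers. Some restriction on $z$ is necessary. Indeed $F$ takes arbitrarily small nonzero values on $\Z^d$, so by homogeneity $|F|(\Z^d)$ is dense in $[0,\infty)$.

We can also say how the orbit escapes. Let $\lambda_1(x)$ be the norm of a shortest nonzero vector of $x$, and for $a=\diag(a_1,\dots,a_d)\in A$ put
$$
|a|:=3+\max_i|\log a_i|,\qquad \ell(a):=|a|/\log|a| .
$$

\begin{thm}\label{thm:escape}
Let $x=E\Z^d$.
\begin{itemize}
\item[(a)] For all $a\in A$ one has $\lambda_1(ax)\gg\ell(a)^{-(d-1)/2}$.
\item[(b)] For compact $Q\subset X$ and $R\ge3$, the set $\{a\in A:|a|\le R,\ ax\in Q\}$ has Haar measure $\ll_Q(R/\log R)^{d-1}$.
\item[(c)] For every splitting $d=m+n$ and all $t\in\R$ one has $\lambda_1(g_tx)\ll\ell(g_t)^{-1/d^2}$.
\end{itemize}
\end{thm}

So this one lattice diverges, in both time directions, under all of the flows $g_t$. In Diophantine terms we obtain the following.

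\begin{cor}\label{cor:singular}
Let $d=m+n$, write the first $m$ rows of $E$ as $(E_1\ E_2)$ with $E_1$ square, and put $s=E_1^{-1}E_2$. Then for all large $T$
$$
(\log T)^{-\frac{d(d-1)}{2m}}\ \ll\ T^{n/m}\psi_s(T)\ \ll\ \Big(\frac{\log T}{\log\log T}\Big)^{-1/d^2}.
$$
In particular $s$ is singular, but not very well approximable.
\end{cor}

These results fall short of the main open question in the area, the conjecture of Cassels, Swinnerton-Dyer and Margulis that bounded $A$-orbits are compact. Our orbits are unbounded, although by Theorem~\ref{thm:escape}(a) only slowly so. They decide neither that conjecture nor Littlewood's, and being countable in number they do not bear on dimension estimates.

All the statements above come from one reduction theorem, which we now formulate. Let $W$ be the affine symmetric group. It consists of the bijections $\nu:\Z\to\Z$, $j\mapsto\nu_j$, with
$$
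\nu_{j+d}=\nu_j+d\quad\text{for all }j,\qquad \sum_{j=1}^d(\nu_j-j)=0 .
$$
For $\nu\in W$ and integers $k\le l$ put
\begin{equation}\label{eq:c}
c_{lk}(\nu):=\prod_{j=k}^{l-1}\frac1{N(\nu_l-\nu_j)},
\end{equation}
and put $c_{lk}(\nu):=0$ for $k>l$. Thus $c_{ll}=1$, $c_{l+d,k+d}=c_{lk}$ and $|c_{lk}|\le N^{k-l}$. Define a $d\times d$ matrix, with indices modulo $d$, by
$$
M(\nu)_{lk}:=\sum_{k'\equiv k\ (\mathrm{mod}\ d)}c_{lk'}(\nu).
$$
For the identity permutation this is $E$. Next define $h_l(\nu)>0$ and $\epsilon_l(\nu)\in\{\pm1\}$ by the finite products
\begin{equation}\label{eq:h}
\epsilon_l(\nu)\,h_l(\nu):=\prod_{j>l,\ \nu_j<\nu_l}N(\nu_l-\nu_j)\ \Big/\prod_{j<l,\ \nu_j>\nu_l}N(\nu_l-\nu_j).
\end{equation}
Both depend only on $l$ modulo $d$. Let $w_\nu$ be the signed permutation matrix with $w_\nu\be_l=\epsilon_l(\nu)\be_{\nu_l}$. Finally, for $a\in A$, again with indices modulo $d$, put
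$$
\xi_l:=\frac{a_{\nu_l}}{h_l(\nu)},\qquad \xi=\xi(a,\nu):=\diag(\xi_1,\dots,\xi_d),\qquad \Delta(\nu):=\max_{1\le j,l\le d}(\nu_l-\nu_j).
$$

\begin{thm}\label{thm:main}
\begin{itemize}
\item[(i)] For every $\nu\in W$ there is $\gamma_\nu\in\Gamma$ with $\gamma_\nu\equiv I\pmod N$ such that
\begin{equation}\label{eq:main}
aE\gamma_\nu=w_\nu\,\xi(a,\nu)\,M(\nu)\qquad\text{for all }a\in A .
\end{equation}
Moreover $\xi(a,\nu)\in A$ and $\det M(\nu)=1$.
\item[(ii)] For every $a\in A$ there is $\nu\in W$ such that all entries of $\xi M(\nu)\xi^{-1}$ have absolute value at most $2$. We call such a $\nu$ {\sl reduced} for $a$.
\item[(iii)] If $\nu$ is reduced for $a$, then $\Delta(\nu)\asymp\ell(a)$ and $\min_l\xi_l\gg\Delta(\nu)^{-(d-1)/2}$. If in addition $a=g_t$, then $\min_l\xi_l\ll\Delta(\nu)^{-1/d^2}$.
\end{itemize}
\end{thm}

\begin{remark}
For $d=2$ the identity \eqref{eq:main} is Lambert's continued fraction $\tanh(1/N)=[0;N,3N,5N,\dots]$. In general the entries of $M(\nu)$ are values of hypergeometric series ${}_0F_{d-1}$, and Lemma~\ref{lem:exchange} below is a contiguity relation, in the tradition of Hermite's approximations to the exponential function; see Roy \cite{Roy19} for a sharp adelic study of those. The closest dynamical precedent is due to Shapira \cite{Sh17}. Building on Cassels' lattices \cite{Cas52}, which come from polynomials $\prod_j(X-m_j)-1$ with widely spaced $m_j$, he constructed sequences of compact orbits that accumulate only on $A\Z^d$. On each of those orbits the parameters $m_j$ are fixed. In our setting they are replaced by the numbers $N\nu_j$, which drift apart along a single orbit.
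\end{remark}

Section~\ref{sec:deduce} derives the results stated before Theorem~\ref{thm:main}. The three parts of that theorem are then proved in \S\ref{sec:exchange}, \S\ref{sec:reduced} and \S\ref{sec:growth}.

\section{Proofs assuming Theorem~\ref{thm:main}}\label{sec:deduce}

\subsection*{Notation}
The constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $d$ and $N$, unless indicated otherwise. For $i\ne j$ let $U_{ij}(r)\in G$ be the matrix that differs from the identity only in the entry $(i,j)$, which equals $r$.

\medskip
Let $\nu$ be reduced for $a$ and put $K=\xi M(\nu)\xi^{-1}$. This matrix has determinant $1$ and bounded entries, so $K^{-1}$ has bounded entries too, and
\begin{equation}\label{eq:K}
aE\gamma_\nu=w_\nu K\xi .
\end{equation}
If $y$ is as in Theorem~\ref{thm:closure}, then $\gamma_\nu y=y$, since $\gamma_\nu\equiv I\pmod N$. Hence $x=Ey$ satisfies
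\begin{equation}\label{eq:minima}
\lambda_1(ax)\asymp\min_l\xi_l,\qquad \lambda_1\big((ax)^*\big)\asymp\min_l\xi_l^{-1}\ge\big(\min_l\xi_l\big)^{d-1},
\end{equation}
where $^*$ denotes the dual lattice.

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Parts (a) and (c) follow at once from \eqref{eq:minima} and Theorem~\ref{thm:main}(iii).

For (b), let $a_\nu$ be the element of $A$ with $\xi(a_\nu,\nu)=I$. Suppose that $|a|\le R$ and $ax\in Q$, and let $\nu$ be reduced for $a$. By \eqref{eq:minima} all the $\xi_l$ are $\gg_Q1$, and their product is $1$. So $aa_\nu^{-1}$ lies in a compact set that depends only on $Q$. Also $\Delta(\nu)\ll R/\log R$, and only $O\big((R/\log R)^{d-1}\big)$ elements of $W$ satisfy this bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singular}]
In operator norm $\|E-I\|\le e^{1/2}-1<1$, so $E_1$ is invertible. We have $E=pu_s$ with $p$ block lower triangular, and $g_tpg_{-t}$ stays bounded for $t\ge0$. Therefore parts (a) and (c) of Theorem~\ref{thm:escape} apply to $g_tu_s\Z^d$ for $t\ge0$. This lattice consists of the vectors
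$$
\big(e^{nt}(s\mathbf q-\mathbf p),\ e^{-mt}\mathbf q\big).
$$
Taking $e^{mt}=T$ in (c) gives the upper bound; for large $T$ the short vector has $\mathbf q\neq0$.

For the lower bound put $b=(d-1)/2$ and $e^{mt}=T(\log T)^b$. If $0<\|\mathbf q\|\le T$, then $\|e^{-mt}\mathbf q\|\le(\log T)^{-b}$. For large $T$ this is smaller than the bound in (a). Hence $e^{nt}\|s\mathbf q-\mathbf p\|\gg(\log T)^{-b}$, which is the required estimate.
\end{proof}

For the remaining proofs we need the limit points of the matrices $M(\nu)$. Consider a sequence in $W$ along which $\Delta(\nu)\to\infty$. After passing to a subsequence we may assume that $w_\nu$ is constant, and that each step $\nu_{j+1}-\nu_j$ is either constant or tends to infinity in absolute value. Call such a sequence {\sl regular}, and call the steps of the second kind {\sl long}. Any $d$ consecutive steps add up to $d$, so every period contains at least two long steps. The long steps cut $\Z$ into intervals, which we call {\sl runs}. Modulo $d$ the runs form a partition of $\Z/d\Z$ into at least two parts.

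\begin{lem}\label{lem:limit}
Along a regular sequence $M(\nu)$ converges to a rational matrix $M$, which is block diagonal with respect to the runs. If $k\le l$ lie in one run, then $M_{lk}$ is the constant value of $c_{lk}(\nu)$. All other entries of $M$ vanish.
\end{lem}

\begin{proof}
If $k\le l$ lie in one run, then every factor in \eqref{eq:c} is constant. Otherwise let $j$ be the last integer before the run that contains $l$. Then $|\nu_l-\nu_j|\to\infty$, and $|c_{lk}|\le N^{k-l}/|\nu_l-\nu_j|$ for all $k\le j$. Summing over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
A nonzero vector with a zero coordinate is contracted exponentially by some one-parameter subgroup of $A$. By \eqref{eq:minima} and Theorem~\ref{thm:main}(iii), neither $x$ nor $x^*$ contains such a vector. So $x$ is totally irrational.

Next we claim that
\begin{equation}\label{eq:boundary}
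\overline{Ax}\ssm Ax=\bigcup AwMy,
\end{equation}
where $(w,M)$ ranges over the limits of $(w_\nu,M(\nu))$ along regular sequences. Taking $a=a_\nu$ in \eqref{eq:main} gives $w_\nu M(\nu)y\in Ax$, so each $wMy$ lies in $\overline{Ax}$. Since $M$ is rational, $wMy$ has a nonzero vector on every coordinate axis. Its orbit is therefore divergent, and different from $Ax$.

Conversely, suppose that a sequence of points $ax$ converges to $z\in X$, and choose a reduced $\nu$ for each $a$. By \eqref{eq:minima} the matrices $\xi$ stay in a compact subset of $A$, and we may assume that they converge. If $\Delta(\nu)$ is bounded, then $\nu$ is constant along a subsequence, and \eqref{eq:main} gives $z\in Ax$. Otherwise some subsequence is regular, and \eqref{eq:main} gives $z\in AwMy$. This proves \eqref{eq:boundary}. The union is countable because the matrices $M$ are rational.

To see that $y$ belongs to the boundary, take $\nu_l=l+2dk_l$ for $1\le l\le d$, where $\sum_lk_l=0$ and all differences between the $k_l$ tend to infinity in absolute value. All steps are long, so $M(\nu)\to I$. For $1\le i\le d$, $i\ne l$, the number of $j\equiv i$ with $j<l$ and $\nu_j>\nu_l$ is $2\max(0,k_i-k_l)$, which is even. Hence $\epsilon_l(\nu)=1$ and $w_\nu=I$, and so $y\in\overline{Ax}$.

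We now identify the limits. Let $p_1,\dots,p_r$ be the values of $\nu$ on a run, and let $V$ be the corresponding block of $M$. The polynomials $P_k(X)=\prod_{j<k}(X-Np_j)$, $1\le k\le r$, form a basis of the integer polynomials of degree less than $r$. By Lemma~\ref{lem:limit},
$$
V_{lk}=P_k(Np_l)/P_l(Np_l)\qquad(1\le k,l\le r).
$$
Thus $V\Z^r$ is the image of $\{(P(Np_l))_l:P\in\Z[X]\}$ under a diagonal matrix. The matrix $w$ sends the coordinate at which $\nu$ takes the value $p$ to the coordinate $p$ modulo $d$. So, up to signs, $wM\Z^d$ lies on one of the orbits $A\Lambda(\mathcal P,\mu)$.

Every pair $(\mathcal P,\mu)$ occurs. Let $I_1,\dots,I_q$ be the parts of $\mathcal P$. For a large integer $k$, place in the positions $1,\dots,d$ first the numbers $\mu_i+dk$ with $i\in I_1$, then the numbers $\mu_i+2dk$ with $i\in I_2$, and so on, using any fixed order within each part. Extend by $\nu_{j+d}=\nu_j+d$. A translation of the argument $j$ makes this an element of $W$. As $k\to\infty$ the long steps are exactly those between different parts. This proves (c).

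Finally, apply the last construction to the partition whose only part with more than one element is $\{i,j\}$, listing $j$ before $i$. Then $wMw^{-1}=U_{ij}\big(\pm1/(N(\mu_i-\mu_j))\big)$. Letting $\mu_i-\mu_j\to\infty$ along a sequence on which $w$ is constant, we find $z\in X$ and nonzero numbers $r_k\to0$ with
$$
U_{ij}(r_k)z\in\overline{Ax}\ssm Ax\qquad\text{for all }k.
$$
Suppose that a closed orbit of a closed subgroup $H$ contains infinitely many of these points. Then it equals $Hz$, and the orbit map from $H/\mathrm{Stab}_H(z)$ onto $Hz$ is a homeomorphism. Since the stabilizer of $z$ in $G$ is discrete, $U_{ij}(r_k)\in H$ for infinitely many $k$, and so $U_{ij}(\R)\subset H$. With $H=A$ this is absurd, so the boundary contains infinitely many orbits, which completes (b). If $H\supset A$ and $Hx$ is closed, then $Hx\supset\overline{Ax}$, so $H$ contains $U_{ij}(\R)$ for all $i\ne j$. Hence $H=G$, which completes (a).
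\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:isolation}]
By the theorem of Margulis quoted in the introduction, $y=ay_0$, where $a\in A$ and $y_0$ is homothetic to a sublattice $L\subset\Z^d$. Let $N$ be a large multiple of $[\Z^d:L]$ and take $x=a\exp(S/N)y_0$. Then $x\to y$ as $N\to\infty$, and Theorem~\ref{thm:closure} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
Total irrationality of $E\Z^d$ shows that $F$ has no nontrivial integer zero. By Theorem~\ref{thm:escape}(c) it takes arbitrarily small values, so it is not proportional to a rational form.

Let $z\in\mathcal Z$. Choose $a\in A$ so that all coordinates of $aEz$ have absolute value $|F(z)|^{1/d}$, and let $\nu$ be reduced for $a$. The vector $z'=\gamma_\nu^{-1}z$ is congruent to $z$ modulo $N$, so none of its coordinates is zero. By \eqref{eq:K},
$$
|F(z)|^{1/d}\asymp\|\xi z'\|\ge\max_l\xi_l\ge1 .
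$$
This proves that $|F|$ is bounded away from zero on $\mathcal Z$.

Now suppose that $|F(z)|\le C$. The same estimate bounds all $\xi_l$ from above in terms of $C$. It then bounds them from below, as their product is $1$, and hence it bounds $\|z'\|$. By \eqref{eq:main},
$$
F(z)=\pm\prod_{l=1}^d\big(M(\nu)z'\big)_l .
$$
Given a convergent sequence of distinct values $F(z)$, pass to a subsequence on which $z'$ and the sign are constant. The permutations $\nu$ are then distinct, so a further subsequence is regular. By Lemma~\ref{lem:limit} the limit of the values is rational.
\end{proof}

\section{An exchange relation}\label{sec:exchange}

In this section we prove part (i) of Theorem~\ref{thm:main}. We first record that each entry of $M(\nu)$ is close to the leading term of its series.

\begin{lem}\label{lem:tail}
If $k\le l<k+d$, then $|M(\nu)_{lk}-c_{lk}(\nu)|\le|c_{lk}(\nu)|/23$.
\end{lem}

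\begin{proof}
For $k'\le l$ the $d$ integers $\nu_l-\nu_j$, $k'-d\le j<k'$, are nonzero, and one of them is divisible by $d$. Hence $|c_{l,k'-d}|\le|c_{lk'}|/(dN^d)\le|c_{lk'}|/24$. Now sum the geometric series.
\end{proof}

For $k\in\Z$ let $s_k\in W$ be the involution that interchanges $j$ and $j+1$ for all $j\equiv k\pmod d$. These involutions generate $W$; see \cite[\S8.3]{BB05}.

\begin{lem}\label{lem:exchange}
Let $\nu\in W$, $\nu'=\nu\circ s_k$ and $\kappa=N(\nu_{k+1}-\nu_k)$. Then
$$
M(\nu)\,U_{k,k+1}(-\kappa)=J\,M(\nu'),
$$
where $J\be_k=\kappa^{-1}\be_{k+1}$, $J\be_{k+1}=-\kappa\,\be_k$, and $J$ fixes the other basis vectors.
\end{lem}

\begin{proof}
Fix $l$. The sequence $f_j=c_{lj}(\nu)$ solves the recurrence
\begin{equation}\label{eq:rec}
f_{j+1}=N(\nu_l-\nu_j)f_j\qquad(j\in\Z).
\end{equation}
The coefficient vanishes only for $j=l$, so a solution of \eqref{eq:rec} is determined by $f_l$.

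Put $f'_j=f_j-\kappa f_{j-1}$ if $j\equiv k+1\pmod d$, and $f'_j=f_j$ otherwise. For $j\equiv k+1$ we have $\kappa=N(\nu_j-\nu_{j-1})$, and so
\begin{align*}
f'_j&=N(\nu_l-\nu_j)f_{j-1}=N(\nu_l-\nu'_{j-1})f'_{j-1},\\
f'_{j+1}&=N^2(\nu_l-\nu_j)(\nu_l-\nu_{j-1})f_{j-1}=N(\nu_l-\nu'_j)f'_j .
\end{align*}
The other relations in \eqref{eq:rec} are unaffected. Since $\nu_l=\nu'_{l'}$ with $l'=s_k(l)$, the sequence $f'$ solves \eqref{eq:rec} for the pair $(\nu',l')$. Therefore $f'_j=f'_{l'}\,c_{l'j}(\nu')$ for all $j$, where
$$
f'_{l'}=\begin{cases}f_{l+1}-\kappa f_l=-\kappa&\text{if }l\equiv k,\\ f_{l-1}=\kappa^{-1}&\text{if }l\equiv k+1,\\ f_l=1&\text{otherwise.}\end{cases}
$$
Summing over residue classes of $j$, we see that row $l$ of $M(\nu)U_{k,k+1}(-\kappa)$ is $f'_{l'}$ times row $l'$ of $M(\nu')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Put $\tilde h_l=\epsilon_lh_l$, and define $D_\nu$ by $D_\nu\be_l=\tilde h_l(\nu)^{-1}\be_{\nu_l}$. Passing from $\nu$ to $\nu'=\nu\circ s_k$ changes the relative order only of the pairs of values $\nu_j,\nu_{j+1}$ with $j\equiv k$. From \eqref{eq:h} we read off, for either sign of $\kappa$, that
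$$
\tilde h_k(\nu')=\kappa\,\tilde h_{k+1}(\nu),\qquad \tilde h_{k+1}(\nu')=-\kappa^{-1}\tilde h_k(\nu),
$$
while the other $\tilde h_l$ do not change. Thus $D_{\nu'}=D_\nu J$, and Lemma~\ref{lem:exchange} becomes
$$
D_\nu M(\nu)\,U_{k,k+1}(-\kappa)=D_{\nu'}M(\nu').
$$
For the identity permutation, $D_\nu M(\nu)=E$. Since $\kappa\in N\Z$ and $\det J=1$, induction on the length of $\nu$ gives $\det D_\nu=\det M(\nu)=1$ and $D_\nu M(\nu)=E\gamma_\nu$ for some $\gamma_\nu\in\Gamma$ with $\gamma_\nu\equiv I\pmod N$. Finally $aD_\nu=w_\nu\,\xi(a,\nu)$, which yields \eqref{eq:main} and $\det\xi=1$.
\end{proof}

\section{Choosing a reduced permutation}\label{sec:reduced}

Fix $a\in A$. To prove part (ii) of Theorem~\ref{thm:main}, we first choose a column of $\xi M(\nu)$ that is nearly as short as possible, and then order the remaining data greedily. The greedy step rests on the following observation. As usual, $\xi_l$ is extended periodically to all $l\in\Z$.

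\begin{lem}\label{lem:cut}
For $l\ge k$, the number $\xi_l|c_{lk}(\nu)|$ depends only on $a$, on the value $p=\nu_l$ and on the set $B=\{\nu_j:j<k\}$. More precisely, it equals
$$
\phi_B(p):=a_p\prod_{q\in B,\ q>p}N(q-p)\ \Big/\prod_{q\notin B,\ q<p}N(p-q).
$$
\end{lem}

\begin{proof}
Compare \eqref{eq:c} with \eqref{eq:h}, and consider $j$ with $k\le j<l$. If $\nu_j>p$, the factor of $|c_{lk}|$ indexed by $j$ cancels the corresponding factor of $1/h_l$. If $\nu_j<p$, it supplies the factor with $q=\nu_j$ in the denominator of $\phi_B(p)$. The remaining factors of $1/h_l$ are the remaining factors of $\phi_B(p)/a_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
For $\nu\in W$ and $k\in\Z$ put
$$
\rho(\nu,k):=\max_{k\le l<k+d}\xi_l|c_{lk}(\nu)|,\qquad \rho_0:=\inf_{\nu,k}\rho(\nu,k).
$$
By \eqref{eq:main}, column $k$ of $w_\nu\xi M(\nu)$ is a nonzero vector of the lattice $aE\Z^d$. By Lemma~\ref{lem:tail} its norm is at most $2\rho(\nu,k)$. Hence $\rho_0>0$, and we can choose $(\nu,k)$ with $\rho:=\rho(\nu,k)<2\rho_0$.

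We may permute the values $\nu_k,\dots,\nu_{k+d-1}$ in any way and extend by $\nu_{j+d}=\nu_j+d$. The result is again in $W$, and the set $B=\{\nu_j:j<k\}$ does not change. By Lemma~\ref{lem:cut}, neither does $\rho(\nu,k)$. We order these values greedily: for $i=k,\dots,k+d-1$ in turn, let $\nu_i$ be a value not yet used at which $\phi_{B_i}$ is largest, where $B_i=B\cup\{\nu_k,\dots,\nu_{i-1}\}$. By Lemma~\ref{lem:cut} the resulting permutation satisfies
\begin{equation}\label{eq:greedy}
\xi_l|c_{li}|\le\xi_i\qquad(k\le i\le l<k+d).
\end{equation}

Now let $k<i<k+d$ and $k+d\le l<i+d$. Then $c_{li}$ is obtained from $c_{l,k+d}$ by dividing by at least one nonzero multiple of $N$. Using periodicity and $N\ge2$, we get
\begin{equation}\label{eq:wrap}
\xi_l|c_{li}|\le\tfrac12\,\xi_{l-d}|c_{l-d,k}|\le\rho/2<\rho_0 .
\end{equation}
But $\rho(\nu,i)\ge\rho_0$. So the maximum that defines $\rho(\nu,i)$ is not attained in the range of \eqref{eq:wrap}, and \eqref{eq:greedy} gives $\rho(\nu,i)=\xi_i$. The same equality holds for $i=k$ by \eqref{eq:greedy} alone. Thus $\xi_l|c_{li}|\le\xi_i$ whenever $i\le l<i+d$. By Lemma~\ref{lem:tail}, all entries of $\xi M(\nu)\xi^{-1}$ have absolute value at most $24/23$.
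\end{proof}

\section{Growth of the weights \texorpdfstring{$h_l$}{h} and divergence of \texorpdfstring{$g_t$}{the flow}}\label{sec:growth}

It remains to prove part (iii). Write $\Delta=\Delta(\nu)$. Note that $\Delta\ge d-1\ge2$, that $\max_{1\le l\le d}|\nu_l|\asymp\Delta$, and that $|\nu_l-\nu_j|\le3\Delta$ whenever $|l-j|<d$.

For $u\in\Z\ssm d\Z$ define $\Pi(u)>0$ by the conditions $\Pi(u)=1$ for $-d<u<0$ and $\Pi(u)=N|u|\,\Pi(u-d)$ for all $u$. Collecting the factors of \eqref{eq:h} according to the class of $j$ modulo $d$ gives
\begin{equation}\label{eq:hPi}
h_l(\nu)=\prod_{l<j<l+d}\Pi(\nu_l-\nu_j).
\end{equation}
Up to a factor that depends only on $u$ modulo $d$, the number $\Pi(u)$ is $(Nd)^{u/d}$ times the absolute value of Euler's Gamma function at $1+u/d$. Stirling's formula, together with the reflection formula when $u<0$, therefore gives
\begin{equation}\label{eq:stirling}
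\log\Pi(u)=\theta(u)+\tfrac12\log|u|+O(1),\qquad \theta(u):=\frac ud\big(\log(N|u|)-1\big).
\end{equation}
We extend $\theta$ to $\R$ by the same formula, with $\theta(0)=0$.

\begin{lem}\label{lem:growth}
Let $1\le l,l'\le d$.
\begin{itemize}
\item[(a)] One has $\log h_l=\nu_l\log\Delta+O(\Delta)$.
\item[(b)] If $|\log(h_l/h_{l'})|\le\log\Delta$, then $|\nu_l-\nu_{l'}|\ll1$.
\end{itemize}
\end{lem}

\begin{proof}
For $|u|\le3\Delta$ we have $\theta(u)=\frac ud\log\Delta+O(\Delta)$. Also $\sum_{l<j<l+d}(\nu_l-\nu_j)=d\nu_l+O(1)$. So (a) follows from \eqref{eq:hPi} and \eqref{eq:stirling}.

For (b) we may assume that $\Delta$ is large. Put $\Theta(v)=\sum_{j=1}^d\theta(v-\nu_j)$. Replacing $u$ by $u-d$ changes $\log\Pi(u)$ by $O(\log\Delta)$ in the relevant range, so
$$
\log h_l=\Theta(\nu_l)+O(\log\Delta).
$$
The function $\Theta$ is a primitive of $\frac1d\sum_{j=1}^d\log(N|v-\nu_j|)$. For every real $v$, at least one of the distances $|v-\nu_j|$ is at least $\Delta/2$, and the negative part of each logarithm has integral at most $2$. Hence for $v<v'$
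$$
\Theta(v')-\Theta(v)\ge\frac{v'-v}d\log\frac\Delta2-2 .
$$
Under the hypothesis of (b) this gives $|\nu_l-\nu_{l'}|\log(\Delta/2)\ll\log\Delta$.
\end{proof}

The next statement is the reason for divergence. A fractional power of $\Delta$ keeps the line $\{g_t\}$ away from all the points $a_\nu$.

\begin{prop}\label{prop:offset}
Let $d=m+n$, $t\in\R$, $\nu\in W$ and $\xi=\xi(g_t,\nu)$. Then
$$
\max_l\xi_l\big/\min_l\xi_l\ \gg\ \Delta^{1/d}.
$$
\end{prop}

\begin{proof}
We may assume that $\Delta$ is large and that the left side is at most $\Delta$. Divide the integers $l$ into two groups, according to whether $\nu_l$ is congruent modulo $d$ to one of $1,\dots,m$ or to one of $m+1,\dots,d$. If $l,l'$ are in the same group, then
\begin{equation}\label{eq:ratio}
h_l/h_{l'}=\xi_{l'}/\xi_l .
\end{equation}
By Lemma~\ref{lem:growth}(b), the values $\nu_1,\dots,\nu_d$ therefore form two clusters of bounded diameter, one for each group. The distance between the clusters is $\Delta+O(1)$.

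Since $d\ge3$, one of the groups contains indices $l,l'\in\{1,\dots,d\}$ with $\nu_l\equiv\nu_{l'}+1\pmod d$. Let $r$ be the number of residue classes in the other group, so that $0<r<d$. In the products \eqref{eq:hPi} for $h_l$ and $h_{l'}$, the factors that come from their own group have bounded arguments and so are $\asymp1$. Each of the $r$ other classes contributes a factor $\Pi(u)$ to $h_l$ and a factor $\Pi(u')$ to $h_{l'}$, where
$$
|u|=\Delta+O(1),\qquad u-u'=O(1),\qquad u-u'\equiv1\pmod d .
$$
By \eqref{eq:stirling}, $\log\big(\Pi(u)/\Pi(u')\big)=\frac{u-u'}d\log\Delta+O(1)$. Adding over the $r$ classes gives
$$
\log(h_l/h_{l'})=\sigma\log\Delta+O(1)\qquad\text{with }\sigma\in\frac rd+\Z .
$$
Thus $|\sigma|\ge1/d$, and the proposition follows from \eqref{eq:ratio}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\nu$ be reduced for $a$, and choose $k$ with $\xi_k=\min_l\xi_l$. For $k\le l<k+d$, Lemma~\ref{lem:tail} and the definition of reducedness give
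$$
\xi_l\,(3N\Delta)^{-(l-k)}\le\xi_l|c_{lk}|\le2\xi_l|M(\nu)_{lk}|\le4\xi_k .
$$
Multiplying these $d$ inequalities and using $\prod_l\xi_l=1$, we obtain $\xi_k\gg\Delta^{-(d-1)/2}$.

In particular $|\log\xi_l|\ll\log\Delta$ for all $l$. By Lemma~\ref{lem:growth}(a),
$$
\log a_{\nu_l}=\log h_l+\log\xi_l=\nu_l\log\Delta+O(\Delta)\qquad(1\le l\le d).
$$
Hence $|a|\asymp\Delta\log\Delta$, that is, $\Delta\asymp\ell(a)$.

Finally, suppose that $a=g_t$. Since $\max_l\xi_l\le\xi_k^{-(d-1)}$, Proposition~\ref{prop:offset} gives $\xi_k^{-d}\gg\Delta^{1/d}$. So $\xi_k\ll\Delta^{-1/d^2}$, as claimed.
\end{proof}

\end{document}
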